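\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ho}{\hat\omega}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sg}{\mathsf g}

\title[Shock formation on black hole spacetimes]{Shock formation for quasilinear wave equations with small data on black hole spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In Minkowski space, small solutions of a quasilinear wave equation that violates the null condition form shocks at the time predicted by John and H\"ormander. We consider such equations on subextremal Kerr spacetimes, with no symmetry or nondegeneracy assumption. For compactly supported data of size $\ve$ with nonzero radiation field, we prove that the lifespan is at most $\exp((\tau_0+o(1))/\ve)$, with $\tau_0$ explicit. On Schwarzschild spacetime this covers all nonzero data supported outside the black hole. If, in addition, the nonlinearity vanishes near the horizon, we show that $\tau_0$ is sharp and that the first singularity is a shock.
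\end{abstract}

\maketitle

\section{Introduction and main results}

We are concerned with the lifespan of smooth solutions of
\begin{equation}\label{1-1}
\Box_g\psi+h^{\alpha\beta}(x,\p\psi)\p_\alpha\p_\beta\psi=0,\qquad
(\psi,\p_t\psi)|_{t=0}=\ve(f_0,f_1),
\end{equation}
where $g$ is a Kerr metric with $|a|<M$, the functions $f_0,f_1$ are smooth and compactly supported, and $\ve>0$ is small.

We use coordinates $t=x^0$ and $x=r\om$, $\om\in S^2$. They are obtained from Boyer--Lindquist coordinates by adding functions of $r$ to the time $t_{BL}$ and to the azimuth. We require that they be regular across the future horizon $r=r_+$ and that the slices $t=\mathrm{const}$ be spacelike. For large $r$ the azimuth is left unchanged, and
\[
\si:=r-t=r_*-t_{BL},
\]
where $r_*$ is the tortoise coordinate. Problem \eqref{1-1} is posed in $r\ge r_e$,  where $r_e<r_+$ is close to $r_+$.

The coefficients $h^{\alpha\beta}(x,p)$ are smooth and symmetric, and $h^{\alpha\beta}(x,0)=0$. For large $r$ they are assumed to be smooth functions of $(1/r,\om,p)$ up to $1/r=0$, with
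\[
h^{\alpha\beta}(x,p)=h^{\alpha\beta\gamma}p_\gamma+O(|p|^2+|p|/r)
\]
for some constants $h^{\alpha\beta\gamma}$. Throughout, the null condition is assumed to fail:
\[
G(\om):=h^{\alpha\beta\gamma}\ho_\alpha\ho_\beta\ho_\gamma\not\equiv0,\qquad \ho=(-1,\om).
\]
An example is $\Box_g\psi=\p_t\psi\,\p_t^2\psi$, for which $G=1$. The lifespan $T_\ve$ is the supremum of all $T$ such that \eqref{1-1} has a smooth solution for $0\le t<T$.

Let $\psi_0$ solve $\Box_g\psi_0=0$ with data $(f_0,f_1)$. Its radiation field is
\[
F(\si,\om)=\lim_{r\to\infty}r\psi_0(r-\si,r\om).
\]
Set
\begin{equation}\label{1-2}
\frac1{\tau_0}=\sup_{\si,\om}\Bigl(-\frac12G(\om)\,\p_\si^2F(\si,\om)\Bigr).
\end{equation}

\begin{theorem}[Main Theorem]\label{thm1}
\textup{(i)} If $F\not\equiv0$, then $0<\tau_0<\infty$, the lifespan is finite for small $\ve$, and
\[
\limsup_{\ve\to0}\ve\log T_\ve\le\tau_0 .
\]
The data with $F\not\equiv0$ form an open dense subset of $C_0^\infty\times C_0^\infty$.

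\textup{(ii)} If $a=0$, then $F\not\equiv0$ for all nonzero data supported in $r>2M$.

\textup{(iii)} Let $a=0$ and $F\not\equiv0$. Suppose that $h=0$ for $r\le r_0$, for some $r_0>2M$. Then
\[
\lim_{\ve\to0}\ve\log T_\ve=\tau_0 .
\]
Moreover, there is a constant $C$ independent of $\ve$ such that $|\p\psi|\le C\ve/r$ for $r\ge r_0$ and $t<T_\ve$, while for $t$ close to $T_\ve$
\begin{equation}\label{1-3}
\frac1{C(T_\ve-t)}\le\|\p^2\psi(t)\|_{L^\infty(r\ge r_0)}\le\frac C{T_\ve-t}.
\end{equation}
\end{theorem}

\begin{remark}
In Minkowski space, the bound $\liminf\ve\log T_\ve\ge\tau_0$ is due to John \cite{J} and H\"ormander \cite{Ho}. Alinhac \cite{A2,A3} proved that it is sharp when the supremum in \eqref{1-2} is attained at a single nondegenerate point. Christodoulou \cite{C} and Speck \cite{S} proved shock formation without this hypothesis for the relativistic Euler equations and for geometric wave equations. See \cite{KWYY} for recent work on the compressible Euler equations. All these results concern perturbations of a constant state on a flat background.
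\end{remark}

\begin{remark}
On black hole backgrounds, blowup is known for semilinear equations; see for instance \cite{CG,LZ}. For quasilinear equations there are global existence theorems under null or weak null conditions \cite{DHRT,LT}. We know of no earlier theorem on multidimensional shock formation from small data on a black hole spacetime. In (iii) the nonlinearity may be active at the photon sphere, where local energy estimates lose derivatives.
\end{remark}

\begin{remark}
We do not prove the matching lower bound when $a\ne0$, or when $h$ does not vanish near the horizon. Nor do we know whether (ii) holds for $a\neq0$. Part (i) and Theorem~\ref{thm2} below are free of these restrictions.
\end{remark}

The mechanism is visible in characteristic coordinates. As shown in Section~2, there is a $\si_0$ such that $\psi$ and $\psi_0$ vanish for $\si\ge\si_0$. Let $s_+=\si_0+2$, $s_-<\si_0$ and $\cS=[s_-,s_+]\times S^2$. For a large number $y_0$, put
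\[
y=\log t,\qquad \rho=1/t,\qquad \tau=\ve(y-y_0).
\]
Given a function $\phi(y,s,\om)$, we set
\[
\Phi(y,s,\om)=(t,(t+\phi)\om),\qquad \mu=\p_s\phi,\qquad \mu_*(y)=\min_\cS\mu .
\]
We define $w$ and $z=(z_1,z_2,z_3)$ by
\[
(\p\psi)\circ\Phi=\ve\rho\,v,\qquad v=w\ho+(0,z).
\]
Finally, let $U=(w,z,\phi)$ and
\[
\bar U=\Bigl(\p_\si F(s,\om),\ 0,\ s+\frac\tau2G(\om)\p_\si F(s,\om)\Bigr).
\]
The symbol $|U|_k$ denotes the supremum over $\cS$, at fixed $y$, of all derivatives in $(y,s,\om)$ of order at most $k$.

\begin{theorem}[Geometric Blowup Theorem]\label{thm2}
Let $|a|<M$, and fix $s_-$, $\bar\tau>0$ and $k\ge2$. There are $c,C>0$ such that the following holds for every small $\eta>0$, every $y_0$ large depending on $\eta$, and every $\ve$ small depending on $\eta$ and $y_0$.

On the set where $y\ge y_0$, $\tau\le\bar\tau$ and $t<T_\ve$, there is a smooth function $\phi$ with $\phi|_{y=y_0}=s$ and $\mu>0$, such that $\Phi$ maps the sets $s=\mathrm{const}$ to characteristic hypersurfaces of \eqref{1-1}. It satisfies
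\begin{equation}\label{1-4}
|U-\bar U|_k\le\eta .
\end{equation}
With $e(y)=\rho\mu_*^{-1/2}$, one has
\begin{equation}\label{1-5}
|z|_{k+1}+|\p_yw|_k+\Bigl|\p_y\phi-\frac\ve2Gw\Bigr|_k\le Ce,\qquad \int e\,dy\le\eta .
\end{equation}
At every point where $\mu\le1/2$,
\begin{equation}\label{1-6}
|\p_sw|\ge c,\qquad -C\ve\le\p_y\mu\le-c\ve .
\end{equation}
\end{theorem}

Thus $U$ stays bounded in $C^k$ while the map $\Phi$ degenerates.

We indicate how these theorems are proved. For Theorem~\ref{thm2} we use Alinhac's blowup system \cite{A2,A3} and his good unknown \cite{A1}, but no Nash--Moser iteration. As in \cite{C}, the highest energies are allowed to blow up like $\mu_*^{-K}$, where $K$ does not depend on the number of derivatives. The low derivatives are then recovered by interpolation and transport, in the spirit of \cite{BSV}.

For the lower bound, we cut the solution off at a late retarded time. What remains is small enough for an argument of Keel--Smith--Sogge type \cite{KSS,MS}. Near the photon sphere this argument needs the coefficients to be integrable in time, as in \cite{DHRT}. We obtain this from Price's law by duality.

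Section~2 deals with the radiation field. Theorem~\ref{thm2} is proved in Section~3. Section~4 contains the estimates behind the lower bound, and Theorem~\ref{thm1} is proved in Section~5.

\smallskip
\textit{Notation.} $\Omega_1,\Omega_2,\Omega_3$ are the rotation fields, and $\nabla_\om$ is the gradient on $S^2$, viewed as a vector in $\mathbb R^3$. The letter $Z$ denotes any of $\p_y,\p_s,\Omega_i$, and $\Gamma$ any of $\p_t,\Omega_i$. Repeated indices are summed.

\section{The radiation field and the constant $\tau_0$}

Let $\Delta=r^2-2Mr+a^2$ and $\varrho^2=r^2+a^2\cos^2\theta$. In the coordinates $(\si,r,\theta,\varphi)$, for large $r$,
\begin{multline}\label{2-1}
\varrho^2\Box_g=a^2\sin^2\theta\,\p_\si^2+2(r^2+a^2)\p_\si\p_r+2r\p_\si+\p_r\Delta\p_r\\
+\frac{4aMr}\Delta\p_\si\p_\varphi-\frac{a^2}\Delta\p_\varphi^2+\Delta_{S^2}.
\end{multline}
We record three consequences.

First, write $\Box_g=g^{\alpha\beta}\p_\alpha\p_\beta+b^\alpha\p_\alpha$ in the coordinates $(t,x)$. Then $g^{\alpha\beta}$ and $r^2b^\alpha$ are smooth functions of $(1/r,\om)$, and
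\begin{equation}\label{2-2}
g^{\alpha\beta}=\operatorname{diag}(-1,1,1,1)+O(r^{-1}),\qquad g^{\alpha\beta}\ho_\alpha\ho_\beta=O(r^{-2}).
\end{equation}

Second, $\si+(1+a^2)/r$ has timelike gradient for large $r$ and decreases to the future. Hence $\si$ is bounded above on the causal future of the support of the data. A smooth solution of \eqref{1-1} satisfies $|\Box_g\psi|\le C|\p\psi|$ locally, so it vanishes outside that set. This gives $\si_0$.

Third, the operator $r\varrho^2\Box_gr^{-1}$ extends smoothly and hyperbolically across $1/r=0$ in the variables $(1/r,\si,\om)$. Therefore $r\psi_0$ is smooth in these variables up to $1/r=0$ (compare \cite{Fr}). In particular, $t\,\p\psi_0$ is smooth in $(\rho,\si,\om)$, and
\begin{equation}\label{2-3}
t\,\p\psi_0=\p_\si F\,\ho+O(\rho)\qquad\text{for bounded }\si .
\end{equation}

We also use Price's law in the following form \cite{MTT}. Its local energy hypothesis holds for $|a|<M$ by \cite{DRSR}; see also \cite{Hi}. There is an integer $m_0$ such that every solution of $\Box_gu=0$ with data $u[0]$ supported in a fixed compact set satisfies
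\begin{equation}\label{2-4}
|u|\le\frac{C}{(1+t)\langle\si\rangle^2}\,\|u[0]\|_{H^{m_0+1}\times H^{m_0}} .
\end{equation}

\begin{lemma}\label{lem2-1}
If $F\not\equiv0$, then $0<\tau_0<\infty$, and the supremum in \eqref{1-2} is attained. The data with $F\not\equiv0$ form an open dense set.
\end{lemma}

\begin{proof}
Applying \eqref{2-4} to $\p_t^j\psi_0$ gives $\p_\si^jF=O(\langle\si\rangle^{-2})$ for all $j$. Suppose that $G\p_\si^2F\ge0$ everywhere. Then $GF$ is convex in $\si$ and tends to zero at both ends, so $GF\equiv0$. The zero set of $G$ has empty interior, so $F\equiv0$. This proves the first statement.

The data with $F\equiv0$ form a closed subspace, so it remains to find one datum outside it. The outgoing null geodesic along the axis crosses $1/r=0$ transversally. Take a geometric optics solution of the extended equation concentrated along this geodesic. For high frequency its trace on $1/r=0$ is nonzero.
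\end{proof}

The next lemma says that on Schwarzschild spacetime some radiation always escapes. Related support theorems are proved in \cite{BW}.

\begin{lemma}\label{lem2-2}
Let $a=0$ and let the data be supported in $r>2M$. If $F\equiv0$, then $\psi_0\equiv0$.
\end{lemma}

\begin{proof}
In this proof $t=t_{BL}$ and $x=r_*$. Let $\Psi(t,x)$ be a real spherical harmonic coefficient of $r\psi_0$. It satisfies
\[
\Psi_{tt}-\Psi_{xx}+V\Psi=0,\qquad V=\Bigl(1-\frac{2M}r\Bigr)\Bigl(\frac{\ell(\ell+1)}{r^2}+\frac{2M}{r^3}\Bigr)>0,
\]
and its data at $t=0$ are supported in some interval $|x|<L$.

\textit{Step 1.} Put $u=t-x$ and $\underline u=t+x$. Since $F\equiv0$, we have $\p_u\Psi=\frac14\int_{\underline u}^\infty V\Psi\,d\underline u'$. Also, $\Psi=0$ when $u\le-L$ and $\underline u\ge L$. Gronwall's inequality for $\sup_{\underline u\ge L}|\Psi|$ gives
\begin{equation}\label{2-5}
\Psi=0\quad\text{for }t+x\ge L .
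\end{equation}
For $x\le-L$ and $t\ge0$, the function $\Psi$ is thus supported in $|t+x|\le L$. Hence
\[
\hat\Psi(x,\la)=\int_0^\infty e^{i\la t}\Psi\,dt
\]
is entire of exponential type in $\la$, and $-\hat\Psi''+V\hat\Psi=\la^2\hat\Psi$ for $x\le-L$. Recall that $\psi_0$ is smooth across the horizon. For real $\la$ this shows that $\hat\Psi$ is uniformly bounded, and that $\hat\Psi'+i\la\hat\Psi\to0$ as $x\to-\infty$.

\textit{Step 2.} For $\operatorname{Im}\la\le0$, $\la\ne0$, let $f=e^{-i\la x}m$ be the solution of the same ordinary differential equation given by
\[
m(x,\la)=1+\int_0^\infty\frac{1-e^{-2i\la s}}{2i\la}(Vm)(x+s,\la)\,ds .
\]
The potential $V$ extends holomorphically to a strip $|\operatorname{Im}x|\le d$, where it is $O(\langle x\rangle^{-2})$. Hence, for $|\la|\ge1$, the function $m$ is holomorphic and uniformly bounded in this strip.

The Wronskian $D(\la)=\hat\Psi f'-\hat\Psi'f$ does not depend on $x\le-L$. It is holomorphic for $\operatorname{Im}\la<0$. Evaluating it at $x=-L$ gives
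\[
|D|\le C|\la|e^{C|\operatorname{Im}\la|}\qquad\text{for }|\la|\ge1,\ \operatorname{Im}\la\le0 .
\]
For real $|\la|\ge1$ we instead let $x\to-\infty$. Since $e^{-2i\la x}m'(x)=-\int_x^\infty e^{-2i\la x'}Vm\,dx'$, a shift of contour gives
\[
|D(\la)|\le C\Bigl|\int_{\mathbb R}e^{-2i\la x}Vm\,dx\Bigr|\le Ce^{-2d|\la|}.
\]
So $\la^{-1}e^{-iC\la}D$ is bounded on $\{\operatorname{Im}\la<0,\ |\la|>1\}$. The map $\la\mapsto\la+1/\la$ takes this region onto a half-plane, and the logarithmic Poisson integral of the boundary values is $-\infty$. Therefore $D\equiv0$.

\textit{Step 3.} For $\la=-i\kappa$ with $\kappa>0$, we have $f>0$ and $f'<0$. Since $D=0$, it follows that $\hat\Psi\hat\Psi'\le0$ at $(-L,-i\kappa)$.

Suppose that $\hat\Psi\not\equiv0$ on $x\le-L$. Let $\hat\Psi(x,-i\kappa)=\kappa^jf_*(x)+O(\kappa^{j+1})$ with $f_*\not\equiv0$. Then $f_*''=Vf_*$ and $f_*f_*'(-L)\le0$. The lower moments of $\Psi$ in $t$ vanish, so
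\[
j!\,f_*=\int_0^\infty(t+x)^j\Psi\,dt,
\]
which is bounded. Thus $f_*^2$ is bounded and strictly convex on $(-\infty,-L]$. This forces $f_*f_*'(-L)>0$, a contradiction.

Consequently $\Psi=0$ for $t\ge0$, $x\le-L$. By \eqref{2-5}, $\Psi$ vanishes for all $t\ge2L$, and so $\Psi\equiv0$.
\end{proof}

\section{Proof of the Geometric Blowup Theorem}

We may increase $k$. Its value will be fixed in Subsection~3.5, and we set $N=2k-2$. In this section $C_0$ and $c$ depend only on $F$, $\cS$, $\bar\tau$ and the equation, and \emph{not on $k$}. The constants $C$ may also depend on $k$. None of them depends on $\eta$, $y_0$ or $\ve$.

\subsection{The blowup system}
Let $p=\p\psi$ and $\sg^{\alpha\beta}=g^{\alpha\beta}+h^{\alpha\beta}(x,p)$. Indices are raised with $\sg$. Then
\begin{equation}\label{3-1}
W:=\sg^{\alpha\beta}\p_\alpha p_\beta+b^\alpha p_\alpha=0,\qquad \p_0p_j-\p_jp_0=0 .
\end{equation}
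Where $\mu>0$, the chain rule reads
\[
\p_\alpha=\bar\p_\alpha+\mu^{-1}\xi_\alpha\p_s,\qquad \bar\p=(\rho\p_y,\ r^{-1}\nabla_\om),\qquad \xi=\ho-\bar\p\phi .
\]
For an arbitrary $U$, put $p\circ\Phi=\ve\rho v$ and define $\cE$, $\cC=(\cC_j)$ and $\cT$ by
\begin{align*}
-2\rho\,\cE&=\sg^{\alpha\beta}\xi_\alpha\xi_\beta,\\
\ve\rho\,\cC_j&=\xi_0\p_sp_j-\xi_j\p_sp_0+\mu(\bar\p_0p_j-\bar\p_jp_0),\\
\ve\rho^2\cT&=\sg^{\alpha\beta}\bar\p_\alpha p_\beta+b^\alpha p_\alpha-\xi_0^{-1}\xi^j(\bar\p_0p_j-\bar\p_jp_0).
\end{align*}
Eliminating $\p_sp_j$ from $\mu W$ gives the identities
\begin{equation}\label{3-2}
\begin{aligned}
\mu(\p_0p_j-\p_jp_0)&=\ve\rho\,\cC_j,\\
\mu W&=\ve\rho^2\mu\,\cT+\ve\rho\,\xi_0^{-1}\xi^j\cC_j-2\ve\rho^2\xi_0^{-1}(\p_sv_0)\,\cE .
\end{aligned}
\end{equation}

We take for $\phi$ the solution of the eikonal equation $\cE=0$ with $\phi|_{y=y_0}=s$. By \eqref{3-1} and \eqref{3-2}, $\cC=\cT=0$ as well. We expand in $\rho$, using \eqref{2-2}, $1/r=\rho/(1+\rho\phi)$ and $\nabla_\om\cdot\om=2$. This yields the blowup system
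\begin{equation}\label{3-3}
\left\{\begin{aligned}
\cE&=\p_y\phi-\tfrac\ve2(Gw+G^jz_j)+\rho R_1=0,\\
\cC&=-\p_sz+\rho R_2=0,\\
\cT&=2\p_yw+\om\cdot(\p_yz-z)+\nabla_\om\cdot z+\rho R_3=0 .
\end{aligned}\right.
\end{equation}
Here $G^j=h^{\alpha\beta j}\ho_\alpha\ho_\beta$. The $R_i$ are smooth functions of $(\ve,\rho,\om,U,ZU)$ when $(U,ZU)$ is bounded and $\rho$ is small. The function $R_1$ contains no derivative of $v$, and does not contain $\mu$.

\subsection{The induction hypothesis}
For fixed $y_0$, the function $\psi/\ve$ depends smoothly on $\ve$ for $y\le y_0+1$, and tends to $\psi_0$ as $\ve\to0$. By \eqref{2-3} and the first equation in \eqref{3-3}, for small $\ve$ we get
\begin{equation}\label{3-4}
|U-\bar U|_{N+1}\le Ce^{-y_0},\qquad y_0\le y\le y_0+1 .
\end{equation}

Assume now that \eqref{1-4} holds on $[y_0,y_1]$, where $y_1\ge y_0+1$, $\ve(y_1-y_0)\le\bar\tau$ and $e^{y_1}<T_\ve$. We will show that it then holds with $\eta/2$ in place of $\eta$. This suffices, for two reasons. The solution of the eikonal equation continues smoothly as long as $\psi$ is smooth and $\phi$ is bounded in $C^2$. Also, since $\p_sv=\mu\p_rv$, the function $\mu$ solves a linear homogeneous transport equation with locally bounded coefficients, and so it stays positive.

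By \eqref{1-4}, $\phi\ge\si_0$ for $s\ge s_+-1$. Hence $v=0$ there, and the second equation in \eqref{3-3} gives
\begin{equation}\label{3-5}
|z|+|\p_sz|\le C\rho .
\end{equation}

\begin{lemma}\label{lem3-1}
One has $|\p_y\mu|\le C_0\ve+C\rho$. Where $\mu\le1/2$, one has $\rho\le e^{-c/\ve}$, and \eqref{1-6} holds. Consequently
\begin{equation}\label{3-6}
\int_{y_0}^y\frac{C_0\ve+C\rho}{\mu_*}\,dy'\le C+C_0'\log\frac2{\mu_*(y)},\qquad
\int_{y_0}^{y_1}e\,dy\le2e^{-y_0}+\frac C\ve e^{-c/\ve},
\end{equation}
where $C_0'$ does not depend on $k$.
\end{lemma}

\begin{proof}
Let $\kappa=\frac12G\p_\si^2F(s,\om)$. By \eqref{1-4} and \eqref{3-3},
\[
|\mu-1-\tau\kappa|\le\eta,\qquad |\p_y\mu-\ve\kappa|\le C_0\ve\eta+C\rho .
\]
If $\mu\le1/2$, then $\tau\kappa\le-1/4$. Hence $\kappa\le-1/(4\bar\tau)$ and $\tau\ge c$, which gives the pointwise statements.

Thus, once $\mu_*$ reaches $1/2$, it decreases at rate at least $c\ve$, and from then on $C\rho\le\ve$. We obtain \eqref{3-6} by splitting the integrals at that time.
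\end{proof}

\subsection{The energy estimate for the linearized system}
For a variation $\dot U=(\dot w,\dot z,\dot\phi)$, let $\dot\cE,\dot\cC,\dot\cT$ be the linearizations of $\cE,\cC,\cT$ at $U$, applied to $\dot U$. Put $\dot v=\dot w\ho+(0,\dot z)$ and
\[
\Xi=\dot\phi/\mu,\qquad V=\dot v-\Xi\,\p_sv,\qquad q_j=V_j-\xi_0^{-1}\xi_jV_0 .
\]
Since $\xi=\ho+O(\rho)$, it follows from \eqref{3-5} that
\begin{equation}\label{3-7}
|\dot w|+|\dot z|+|\dot\phi|\le C_0(|V|+|\Xi|),\qquad |\dot z|\le|q|+C\rho(|V|+|\Xi|).
\end{equation}
All integrals in the rest of this section, unless marked otherwise, are taken over $\cS$ with respect to $ds\,d\om$.

\begin{lemma}\label{lem3-2}
Suppose that $\dot v=0$ near $s=s_+$. There is an energy $\mathsf e(y)$, comparable to $\int\mu(|V|^2+\Xi^2)$ with constants $C_0$, such that
\begin{multline*}
\mathsf e'+c\,t\int|q|^2\le(C_0\ve+C\rho)\int(|V|^2+\Xi^2)\\
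+C_0\int\Bigl((|V|+|\Xi|)|\dot\cE|+|V||\dot\cT|+t|q||\dot\cC|\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
\textit{Step 1: The estimate for $V$.} The variation of $p$ at a fixed point $(t,x)$ is $\ve P$, where $P=\rho V$. We linearize \eqref{3-2} at the solution, where \eqref{3-1} and \eqref{3-3} hold. This gives
\begin{equation}\label{3-8}
\begin{aligned}
\mu(\p_0P_j-\p_jP_0)&=\rho\,\dot\cC_j,\\
\mu\,\sg^{\alpha\beta}\p_\alpha P_\beta&=\rho^2\mu\,\dot\cT+\rho\,\xi_0^{-1}\xi^j\dot\cC_j-2\rho^2\xi_0^{-1}(\p_sv_0)\dot\cE+O(\Lambda|P|),
\end{aligned}
\end{equation}
where $\Lambda=\mu(|\p p|+r^{-2})\le\rho(C_0\ve+C\rho)$.

Consider the current $J^\alpha=-P^\alpha P_0+\frac12\delta^\alpha_0P^\beta P_\beta$. It satisfies
\[
\p_\alpha J^\alpha=-P_0\,\sg^{\alpha\beta}\p_\alpha P_\beta+P^j(\p_0P_j-\p_jP_0)+O(\mu^{-1}\Lambda|P|^2).
\]
Write $P=\xi_0^{-1}P_0\,\xi+\rho(0,q)$. Since $\xi$ is null,
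\[
J^0=\tfrac12(-\sg^{00}P_0^2+\sg^{ij}P_iP_j),\qquad
J^\alpha\xi_\alpha=\tfrac12\rho^2\xi_0\,\sg^{ij}q_iq_j\le-\tfrac14\rho^2|q|^2 .
\]
When we insert \eqref{3-8}, the coefficient of $\rho\,\dot\cC_j$ is $P^j-\xi_0^{-1}\xi^jP_0=\rho\,\sg^{ij}q_i$. Therefore
\[
t^3\mu\,|\p_\alpha J^\alpha|\le C_0\bigl(|V||\dot\cT|+|V||\dot\cE|+t|q||\dot\cC|\bigr)+(C_0\ve+C\rho)|V|^2 .
\]
Now apply the divergence theorem to $e^sJ$, using $dx=r^2\mu\,ds\,d\om$ and $\p_\alpha s=\xi_\alpha/\mu$. There is no flux through $s=s_+$, and the flux through $s=s_-$ has the favorable sign. We get
\[
\frac d{dy}\int e^sr^2\mu J^0\le t\int e^sr^2\bigl(\mu\,\p_\alpha J^\alpha+J^\alpha\xi_\alpha\bigr).
\]
As $r/t$ is close to $1$, this is the required estimate for $\int\mu|V|^2$.

\textit{Step 2: The estimate for $\Xi$.} We have
\[
\dot\cE=X\dot\phi+\cE_\phi\dot\phi+\cE_v\dot v,\qquad X=(1+\rho a_0)\p_y+\rho\,a'\cdot\nabla_\om .
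\]
Here $a_0,a'$ are bounded in $C^1$, and $|\cE_v|\le C_0\ve+C\rho$. Differentiating $\cE=0$ in $s$ gives $X\mu+\cE_\phi\mu+\cE_v\p_sv=0$. Hence
\[
\mu X\Xi=\dot\cE-\cE_vV .
\]
Multiply by $2\Xi$, integrate, and use the bound for $\p_y\mu$ from Lemma~\ref{lem3-1}. This gives the required estimate for $\int(1+\rho a_0)\mu\,\Xi^2$. We let $\mathsf e$ be the sum of the two energies.
\end{proof}

\subsection{Higher-order estimates}
\begin{lemma}\label{lem3-3}
There is a constant $K$, independent of $k$, such that $|U|_{N-2}\le C\mu_*^{-K}$ on $[y_0,y_1]$.
\end{lemma}

\begin{proof}
For $1\le|I|\le N$, we take $\dot U=Z^IU$ and mark the corresponding quantities with the subscript $I$. Let
\[
H_j^2=1+\sum_{1\le|J|\le j}(|V_J|^2+\Xi_J^2).
\]
Apply $Z^I$ to \eqref{3-3} and subtract the linearization. What remains of $Z^I(\rho R_i)$ is $\rho$ times a sum of products of derivatives of $U$ of order at most $N$. In each product, at most one factor has order greater than $N/2+1=k$. The term $\p_sz$ commutes with $Z^I$ exactly. By \eqref{1-4}, \eqref{3-5} and \eqref{3-7}, we obtain
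\begin{align*}
|\dot\cE_I|&\le C\ve H_{|I|-1}+C\rho H_N,\qquad |\dot\cC_I|\le C\rho H_N,\\
|\dot\cT_I|&\le C\sum_{|J|\le N}|Z^Jz|+C\rho H_N\le C\sum_{1\le|J|\le N}|q_J|+C\rho H_N .
\end{align*}

For a small $\vartheta>0$, set
\[
\mathsf E=1+\sum_I\vartheta^{2|I|}\mathsf e_I,\qquad
\mathsf D=1+\sum_I\vartheta^{2|I|}\int(|V_I|^2+\Xi_I^2),
\]
so that $\mathsf D\le C_0\mathsf E/\mu_*$. We add up the inequalities of Lemma~\ref{lem3-2} with these weights. The terms $C\ve H_{|I|-1}$ contribute at most $C\vartheta\ve\mathsf D$, and we fix $\vartheta=\vartheta(k)$ so that this is at most $\ve\mathsf D$.

Every other term that contains a $q_J$ is bounded by $C|q_J|H_N$. It is absorbed by the flux $c\,t\,\vartheta^{2|J|}|q_J|^2$, at the cost of $C\rho H_N^2$. Therefore
\[
\mathsf E'\le(C_0\ve+C\rho)\,\mathsf E/\mu_* ,
\]
where $C_0$ is still independent of $k$. By \eqref{3-4} and \eqref{3-6}, $\mathsf E\le C\mu_*^{-C_0'}$. Hence $\mathsf D\le C\mu_*^{-C_0'-1}$. The lemma follows from \eqref{3-7} and Sobolev's inequality on the three-dimensional set $\cS$.
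\end{proof}

\subsection{Completion of the proof}
Take $k\ge4K+4$. By Lemma~\ref{lem3-1}, $\mu_*(y')\ge\min(1/2,\mu_*(y))$ for $y'\le y$. For $y\ge y_0+1$, we interpolate between \eqref{1-4} and Lemma~\ref{lem3-3} on $[y-1,y]\times\cS$. For smaller $y$ we use \eqref{3-4}. In both cases
\[
|U|_{k+2}\le C\mu_*^{-2K/(k-4)}\le C\mu_*^{-1/2},
\]
and hence
\[
|\rho R_i|_{k+1}\le C\rho(1+|U|_{k+2})\le Ce .
\]

Integrating the second equation of \eqref{3-3} from $s=s_+$ gives $|z|_{k+1}\le Ce$. The other two equations then give the remaining pointwise bounds in \eqref{1-5}. In particular,
\[
|\p_yw|_k+|\p_yz|_k\le Ce,\qquad
|\p_y(\phi-\bar\phi)|_k\le C\ve|w-\bar w|_k+Ce ,
\]
where $\bar w,\bar\phi$ are the components of $\bar U$. We integrate in $y$, first for $w$ and $z$ and then for $\phi$. By \eqref{3-4} and \eqref{3-6},
\[
|U-\bar U|_k+\int e\,dy\le Ce^{-y_0}+C\ve^{-1}e^{-c/\ve}.
\]
The right side is at most $\eta/2$ if $y_0$ is large and $\ve$ is small. This closes the induction and proves Theorem~\ref{thm2}. \qed

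\section{The lower bound on the lifespan}

In this section the assumptions of Theorem~\ref{thm1}(iii) are in force. We may assume that $r_0<3M$. We fix $r_1\in(2M,r_0)$, and set $n=4m_0+20$ and $\bar\tau=2\tau_0$.

Let $A$ be large and $\delta=1/A$. We apply Theorem~\ref{thm2} with $s_-=-A-2$ and $k=n+5$, and with $\eta$ small depending on $A$. Let $t_0=e^{y_0}$. We work on $t_0\le t<T$, where $T\le T_\ve$ and $\ve\log T\le\bar\tau$. The constants $C$ do not depend on $A$, $\eta$, $y_0$ or $\ve$.

\begin{proposition}\label{prop4}
If $A$ is large enough, then $|\p\psi|+|\p^2\psi|\le C\ve/r$ in the region $t_0\le t<T$, $\si\le-A$, $r\ge r_0$.
\end{proposition}

We begin with two linear estimates. Write
\begin{gather*}
[u]_j=\sum_{|I|\le j}\bigl(|\p\Gamma^Iu|+r^{-1}|\Gamma^Iu|\bigr),\\
\cQ[u]=r^{-2}\Bigl(|g^{-1}(dr,du)|^2+\Bigl(1-\frac{3M}r\Bigr)^2|\p u|^2\Bigr)+r^{-4}u^2,\\
\cN[u]^2=\sup_t\int[u]_0^2\,dx+\iint\cQ[u]+\ve\iint_{r\ge5M}r^{-1}[u]_0^2 .
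\end{gather*}
Double integrals are taken with respect to $dx\,dt$. Let $P=\Box_g+h^{\alpha\beta}\p_\alpha\p_\beta$, where $h$ is evaluated on $\psi$.

\begin{lemma}\label{lem4-1}
If $u$ is supported in $r\le t$, and $|h|$ is small on its support, then
\[
\cN[u]^2\le C\|\p u(t_0)\|_{L^2}^2+C\iint|Pu|\,[u]_0+C\iint(|\p h|+r^{-1}|h|)[u]_0^2 .
\]
\end{lemma}

\begin{proof}
We use the multiplier constructed in \cite{MMTT}. It consists of a stationary vector field $X$ and a stationary function $\varkappa$ with
\[
|X|+r|\p X|+r|\varkappa|+r^2|\p\varkappa|\le C .
\]
On uniformly spacelike slices it gives
\[
\|\p u(t)\|_{L^2}^2+\iint\cQ[u]\le C\|\p u(t_0)\|_{L^2}^2+C\Bigl|\iint(Xu+\varkappa u)\Box_gu\Bigr| .
\]
We substitute $\Box_gu=Pu-h^{\alpha\beta}\p_\alpha\p_\beta u$ and integrate the last term by parts. Together with Hardy's inequality, this bounds the first two parts of $\cN[u]^2$.

For the third part, let $R\ge5M$. Use the multiplier $f\p_r+f/r$ with $f=r/(r+R)$, cut off to $r\ge4M$. In Minkowski space its bulk term is nonnegative, and it dominates $R^{-1}[u]_0^2$ on $R\le r\le2R$ \cite{MS}. The cutoff and the difference between $g$ and the Minkowski metric produce errors bounded by $C\cQ[u]$, uniformly in $R$. The terms with $h$ are treated as before. It remains to sum over the $O(1/\ve)$ dyadic values $R\le T$.
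\end{proof}

Let $\mathcal K=\{r_0\le r\le5M\}$ and $\mathcal K'=\{r_1\le r\le6M\}$.

\begin{lemma}\label{lem4-2}
Suppose that $u$ is supported in $r\le t$, and that $\Box_gu$ is supported in $r\ge r_0$. Then
\[
\int\|u\|_{H^1(\mathcal K)}dt\le C_{t_0}D+C\sum_{i\le2m_0+4}\Bigl(\iint\frac{|\Box_g\p_t^iu|}r+\int\|\Box_g\p_t^iu\|_{L^2(\mathcal K')}dt\Bigr),
\]
where $D$ is a Sobolev norm of the derivatives of $u$ on $t=t_0$.
\end{lemma}

\begin{proof}
The spatial part of $\Box_g$ is elliptic on $\mathcal K'$. Applying interior regularity $m_0+2$ times gives
\[
\|u\|_{H^1(\mathcal K)}\le C\sum_{i\le2m_0+4}\bigl(\|\p_t^iu\|_{H^{-m_0}(\mathcal K')}+\|\Box_g\p_t^iu\|_{L^2(\mathcal K')}\bigr).
\]
From $\p_t^iu$ we subtract the free wave with the same data at $t_0$. By \eqref{2-4}, that wave contributes at most $C_{t_0}D$. Let $u_i$ be the difference.

For $\varphi\in C_0^\infty(\mathcal K')$, let $u^*$ be the backward free wave with data $(0,\varphi)$ at $t=t'$. The reflection $t_{BL}\mapsto-t_{BL}$ and \eqref{2-4} give
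\[
|u^*|\le C\|\varphi\|_{H^{m_0}}\,r^{-1}\langle t'-t_{BL}-r_*\rangle^{-2}\qquad\text{for }r\ge r_0 .
\]
By Green's formula,
\[
\|u_i(t')\|_{H^{-m_0}(\mathcal K')}\le C\iint_{t\le t'}\frac{|\Box_g\p_t^iu|}{r\langle t'-t_{BL}-r_*\rangle^2}.
\]
Integration in $t'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4}]
Let $\chi(\si)$ equal $1$ for $\si\le-A$ and $0$ for $\si\ge-A+1$. Set $\zeta=\chi(\psi-\ve\psi_0)$. Then
\[
P\zeta=S_1+S_2,\qquad S_1=-\ve\chi h^{\alpha\beta}\p_\alpha\p_\beta\psi_0,\qquad S_2=[P,\chi](\psi-\ve\psi_0).
\]
At $t=t_0$, all derivatives of $\zeta$ are bounded by $C_{t_0}\ve^2$. The pointwise estimates below are made in the region $\si\le-A+1$, $r\ge r_1$. There we put
\[
B=\delta\ve\,t^{-1}\langle\si\rangle^{-1},
\]
and we extend $B$ by zero.

\textit{Step 1: The source terms.} The fields $\Gamma$ commute with $\Box_g$. Moreover, $\Box_g+\Lambda\p_t^2$ is uniformly elliptic away from the horizon for a large constant $\Lambda$. Hence \eqref{2-4} holds for all derivatives $\p^\alpha\Gamma^I\psi_0$ in $r\ge r_1$. In particular, each derivative of $F$ is $O(\delta^2)$ near $\si=-A$.

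Let $\Theta=t\psi/\ve$. In the coordinates of Theorem~\ref{thm2},
\[
\Theta=-\int_s^{s_+}\mu(w+\om\cdot z)\,ds' .
\]
By \eqref{1-4}, $\Theta$ is close to $F+\frac\tau4G(\p_\si F)^2$. So on the strip $-A\le\si\le-A+1$, its derivatives in $(y,\si,\om)$ of order at most $n+3$ are $O(\delta^2)$. It follows that
\begin{equation}\label{4-1}
|\p^\alpha\Gamma^I(\psi-\zeta)|\le CB,\qquad |\alpha|\le2,\quad |I|\le n .
\end{equation}

By \eqref{1-5}, $\p_y\Theta=\frac\ve4Gw^2+O(C_Ae)$ at fixed $s$. Hence $\p_y\Theta=-\frac\ve4Gw^2+O(C_Ae)$ at fixed $\si$. On the other hand, \eqref{2-1} gives
\[
[\Box_g,\chi]\psi=2\ve\rho^2\chi'\,\p_y\Theta|_\si+O(C_A\ve\rho^3),\qquad [\Box_g,\chi]\psi_0=O(C_A\rho^3).
\]
These relations may be differentiated $n$ times. Therefore
\[
|\Gamma^IS_2|\le\ve\rho^2(C\ve\delta^4+C_Ae),\qquad|I|\le n .
\]
We also have $|\Gamma^IS_2|\le CB$, from the bound on $\Theta$. Put $Y=B^2+\sum_{|I|\le n}|\Gamma^IS_2|$. Since $\int e\,dy\le\eta$ and $\ve\log T\le\bar\tau$, we obtain
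\begin{equation}\label{4-2}
\begin{gathered}
Y\le CB,\qquad \|B\|_{L^2_x}\le C\delta\ve,\\
\int\|Y\|_{L^2_x}dt+\iint\frac{Y+B^2}r\le C\delta^2\ve .
\end{gathered}
\end{equation}

\textit{Step 2: Pointwise estimates.} Let
\[
\cN^2=\sum_{|I|\le n}\cN[\Gamma^I\zeta]^2,\qquad
m=[\zeta]_{n/2}+\sum_{|J|\le n/2}|\p^2\Gamma^J\zeta| .
\]
We make the induction hypothesis that $\cN\le\delta\ve$ and $m\le\delta$.

By \eqref{4-1}, $|\Gamma^Ih|\le C([\zeta]_{|I|}+B)$ and $|\p h|\le C(m+B)$. Hence, for $|I|\le j\le n$,
\[
|P\Gamma^I\zeta|\le C(m+B)\Bigl([\zeta]_j+\sum_{|J|<j}|\p^2\Gamma^J\zeta|\Bigr)+CY .
\]
In $r\ge r_1$ the equation can be solved for the second radial derivative, so that $|\p^2u|\le C([u]_1+|Pu|)$. Since $m+B$ is small, we can absorb the second derivatives and obtain
\begin{equation}\label{4-3}
\sum_{|J|<j}|\p^2\Gamma^J\zeta|\le C([\zeta]_j+Y),\qquad
|P\Gamma^I\zeta|\le C(m+B)[\zeta]_j+CY .
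\end{equation}
Now apply Sobolev's inequality, with one radial and two angular derivatives, on a shell $\Sigma$ of bounded width that contains the given point. This gives
\begin{equation}\label{4-4}
m\le\frac Cr\bigl\|[\zeta]_{n/2+4}+Y\bigr\|_{L^2(\Sigma)}+CY\le\frac{C\delta\ve}r .
\end{equation}
In particular, the hypothesis $m\le\delta$ is improved.

\textit{Step 3: Integrability in time near the photon sphere.} On compact sets, $[\zeta]_{n-1}^2\le C\sum_{|I|\le n}\cQ[\Gamma^I\zeta]$. Together with \eqref{4-2}--\eqref{4-4}, this gives
\[
\iint\frac{([\zeta]_{n-1}+m+B)^2}r+\int\sup_{\mathcal K'}(m+B)^2dt\le C\delta^2\ve .
\]
For $|J|\le n-2$, \eqref{4-3} yields
\[
|\Box_g\Gamma^J\zeta|\le C(m+B)[\zeta]_{n-1}+CY .
\]
This function is supported in $r\ge r_0$. We apply Lemma~\ref{lem4-2} to $\Gamma^I\zeta$ with $|I|\le n/2+4$, which is possible because $n/2+2m_0+8=n-2$. By \eqref{4-4} and the Cauchy--Schwarz inequality,
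\begin{equation}\label{4-5}
\int\sup_{\mathcal K}m\,dt\le C_{t_0}\ve^2+C\delta^2\ve\le\delta .
\end{equation}

\textit{Step 4: The energy estimate.} Lemma~\ref{lem4-1}, \eqref{4-2} and \eqref{4-3} give
\[
\cN^2\le C_{t_0}\ve^4+C\delta^2\ve\,\cN+C\iint_{r\ge r_0}(m+B)[\zeta]_n^2 .
\]
Since $B\le\delta\ve/t$, the term with $B$ is at most $C\delta\cN^2$. The same bound holds for the term with $m$. In $r\ge5M$ it follows from \eqref{4-4}, and in $\mathcal K$ from \eqref{4-5}.

For large $A$ and small $\ve$, we conclude that $\cN\le C\delta^2\ve\le\delta\ve/2$. This closes the induction. The proposition now follows from \eqref{4-1} and \eqref{4-4}.
\end{proof}

\section{Proof of the Main Theorem}

(i) The statements about $\tau_0$ and about the data are in Lemma~\ref{lem2-1}. Choose $s_-$ so that the supremum in \eqref{1-2} is attained in $\cS$, and take $\bar\tau=2\tau_0$. By \eqref{1-4},
\begin{equation}\label{5-1}
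\Bigl|\mu_*-\Bigl(1-\frac\tau{\tau_0}\Bigr)\Bigr|\le\eta
\end{equation}
as long as $t<T_\ve$ and $\tau\le\bar\tau$. Since $\mu_*>0$, we get
\[
\ve(\log T_\ve-y_0)\le(1+\eta)\tau_0 .
\]
We let $\ve\to0$, and then $\eta\to0$.

\smallskip
(ii) This is Lemma~\ref{lem2-2}.

\smallskip
(iii) Take $A$ so large that Proposition~\ref{prop4} holds and the supremum in \eqref{1-2} is attained in $\cS$. By (i), both Theorem~\ref{thm2} and Proposition~\ref{prop4} apply on the whole interval $t_0\le t<T_\ve$. The regions they describe cover the support of $\psi$ in $r\ge r_0$. There they give
\begin{equation}\label{5-2}
|\p\psi|\le\frac{C\ve}r,\qquad |\p^2\psi|\le C\ve+\frac{C\ve}{t\mu_*} .
\end{equation}
For $t\le t_0$, the bound on $\p\psi$ follows from the convergence of $\psi/\ve$ to $\psi_0$.

The equation is linear for $r\le r_0$. If $\mu_*$ stayed bounded away from zero, then \eqref{5-2} and the usual continuation criterion \cite[Section~6.4]{Ho} would extend $\psi$ beyond $T_\ve$. Hence, by \eqref{1-6}, $\mu_*\to0$ as $t\to T_\ve$. Then \eqref{5-1} gives
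\[
|\ve(\log T_\ve-y_0)-\tau_0|\le\eta\tau_0 .
\]
As $\eta$ is arbitrarily small, $\ve\log T_\ve\to\tau_0$.

Finally, for $t$ close to $T_\ve$, \eqref{1-6} shows that $\mu_*$ is comparable to $\ve\log(T_\ve/t)$, and so to $\ve(T_\ve-t)/t$. With \eqref{5-2}, this gives the upper bound in \eqref{1-3}. At a point where $\mu=\mu_*$, we have
\[
|\p_r\p_t\psi|=\frac{\ve|\p_sw|}{t\mu_*}\ge\frac{c\,\ve}{t\mu_*},
\]
which gives the lower bound. \qed

\end{document}
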